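# EVERY FINITE GROUP ACTS ON ALMOST ALL VERY EXOTIC SPHERES IN A PERIODIC FAMILY

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hsiang and Hsiang asked whether every exotic sphere has a smooth circle action, and Schultz asked the same question for $\mathbb Z/p$. For very exotic spheres, which bound no parallelizable manifold, both questions have been studied one class or one family at a time. We prove a general theorem for finite groups. Fix a $v_h$-periodic family in the stable stems, at any prime and any height. Then every finite group $G$ acts smoothly and effectively on all but finitely many of the corresponding homotopy spheres. In dimension $n$, even the product $G^{\lfloor\delta n\rfloor}$ acts, for a constant $\delta>0$, and this rate of growth is optimal. The proof combines smoothing theory with telescopic Tate vanishing. We also show that the construction cannot give circle actions on the spheres of the $\beta$-family.

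## 1. Introduction

Let $\Theta_n$ be the group of oriented homotopy $n$-spheres, $n\ge5$. The Kervaire–Milnor invariant
$$\varphi:\Theta_n\to\operatorname{coker}J_n$$
has as its kernel the *bp spheres*, which bound parallelizable manifolds [KM63]. The remaining spheres are called *very exotic*. The bp spheres are links of singularities with large symmetry groups [Bri66]. Very exotic spheres are known mainly through stable homotopy theory, and two basic questions about them are open.

**Question 1.1** (Hsiang–Hsiang [HH68]). Is there a smooth effective $S^1$-action on every exotic sphere?

**Question 1.2** (Schultz [Sch85]). Is there a smooth effective $\mathbb Z/p$-action on every exotic sphere, for every prime $p$?

The closest earlier results are the following.

1. Bredon [Bre67] constructed actions by changing the smooth structure near an orbit of a linear action. This applies, for example, to suitable multiples of $\eta$ and $\nu$.
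2. Schultz [Sch85] and Stolz [Sto88] constructed $\mathbb Z/p$-actions on spheres whose invariants are Mahowald invariants. Quigley [Qui22] used their theorems to find many examples through dimension 100. Botvinnik and Quigley [BoQ23] studied versions for $S^1$, $S^3$ and products of these groups.
3. Bauer and Quigley [BaQ26] found several $v_2$-periodic families with free $S^1$- or $S^3$-actions. Basu and Biswas [BB26] found further families.
4. In the other direction, Lawson and Yau [LY74] proved that a homotopy sphere with nonzero $\alpha$-invariant has no nontrivial smooth $S^3$-action. Schultz [Sch74] proved nonexistence theorems for finite groups.

The positive results rest on a specific relation or computation in the stable stems. We show that for finite groups no computation is needed: periodicity alone produces the actions.

Fix a prime $p$ and a height $h\ge1$. Let $X$ be a finite spectrum of type $h$ with finite $p$-primary homology, and let $v:\Sigma^dX\to X$ be a $v_h$-self-map [HS98]. We say that $\alpha\in\pi_n^s$ is *divisible by $v^t$* if it can be written as a composite
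$$S^n\xrightarrow{\ a\ }\Sigma^{i+td}X\xrightarrow{\ v^t\ }\Sigma^iX\xrightarrow{\ b\ }S^0$$
for some $i$, $a$ and $b$. Keeping $a$ and $b$ fixed up to suspension and letting $t$ vary gives a *periodic family* $\alpha_t=bv^ta$.

**Theorem A.** *Let $v$ be as above and let $G$ be a finite group. There is an integer $N$ with the following property. Let $r\ge1$, and let $\Sigma$ be a homotopy sphere of dimension at least $Nr$ such that $\varphi(\Sigma)$ is represented by a class divisible by $v^{Nr}$. Then $\Sigma$ admits a smooth effective action of $G^r$.*

*After taking the connected sum of $\Sigma$ with a suitable bp sphere, the action can be chosen topologically conjugate to a linear action.*

The integer $N$ does not depend on $a$ or $b$. The conclusion holds for every sphere with the given invariant, in both even and odd dimensions.

**Corollary B.** *Let $(\alpha_t)$ be a periodic family and let $G$ be a finite group. Then $G$ acts smoothly and effectively on all but finitely many of the homotopy spheres whose invariant is represented by some $\alpha_t$. More precisely, there is a $\delta>0$ such that $G^{\lfloor\delta n\rfloor}$ acts smoothly and effectively on each such sphere of sufficiently large dimension $n$.*

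So Question 1.2 has a positive answer, with finitely many exceptions, in every periodic family. Examples of families of very exotic spheres to which this applies are:

- those given by Adams's classes $\mu_{8t+1}$ and $\eta\mu_{8t+1}$ [Ada66];
- those given by $\beta_t$ for $p\ge5$ and by $\gamma_t$ for $p\ge7$ [Smi70, MRW77];
- the $144$-periodic families at $p=3$ [BP04];
- the $192$-periodic families at $p=2$ detected by topological modular forms [BMQ23].

By Smith theory, $(\mathbb Z/p)^r$ can act effectively on a homotopy $n$-sphere only if $r\le n+1$. Hence the largest such $r$ grows linearly in $n$ along a periodic family, as it does for the standard spheres.

Finiteness of $G$ matters. The spheres with invariant $\mu_{8t+1}$ have nonzero $\alpha$-invariant, so by Lawson–Yau none of them has a nontrivial $S^3$-action. By Corollary B, every finite group acts on almost all of them.

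The proof of Theorem A has three steps.

First, we change the smooth structure on the orbit space of the free part of a linear action. The homotopy spheres obtained in this way are the image of a transfer map in the homology theory defined by $TOP/O$ (Section 2). This is Bredon's construction with the single orbit replaced by an approximation to $EG$. The relevance of transfers to actions on homotopy spheres is familiar from Schultz's work. For $\mathbb Z/p$, a factorization criterion also appears in Krannich–Randal-Williams [KRW26].

Second, we move a periodic family from the stable stems to the homotopy groups of $TOP/O$ (Section 3.1). This removes any need to compute surgery obstructions.

Third, we show that a power of $v$ factors through the transfer (Section 3.2). The input is Kuhn's telescopic Tate vanishing theorem [Kuh04]. That theorem generalizes work of Mahowald and Shick [MS88] for $\mathbb Z/2$, and its relation to splittings of the transfer is also used by Clausen and Mathew [CM17]. What is new here is its use to construct group actions.

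We do not settle Question 1.1, nor Question 1.2 for the initial members of a family. For the circle there is an obstruction to our method.

**Theorem C.** *Let $p$ be odd and $n$ even. Suppose that $\Sigma^n$ is obtained by re-smoothing the free part of a linear effective $S^1$-action on $S^n$, in the sense of Section 2.1. Then the $p$-component of $\varphi(\Sigma)$ has Adams–Novikov filtration at least $3$. In particular, it is not $\beta_t$.*

## 2. Reductions to stable homotopy theory

The space $TOP/O$ is an infinite loop space [BV73]. Write $TOP/O=\Omega^\infty\mathbf t$. For $n\ge5$ we have $\pi_n\mathbf t=\Theta_n$ [KS77]. Up to sign, the map $\pi_n(TOP/O)\to\pi_n(F/O)$ is $\varphi$ followed by the inclusion $\operatorname{coker}J_n\subseteq\pi_n(F/O)$. Signs will not matter, because all of our conditions are preserved by reversing orientation.

### 2.1. From smoothings of orbit spaces to actions

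Let a compact Lie group $K$ act orthogonally on $\mathbb R^n$, and hence on $S^n=\mathbb R^n\cup\{\infty\}$. Let $U\subseteq\mathbb R^n$ be an invariant open set on which $K$ acts freely, and put $\bar U=U/K$. On one-point compactifications there is a map
$$c:S^n\longrightarrow U^+\longrightarrow\bar U^+,$$
given by collapsing and then projecting. Let $f:\bar U\to TOP/O$ be a map that is constant at the basepoint outside a compact set. We say that the homotopy sphere $[f\circ c]\in\pi_n(TOP/O)$ is obtained by *re-smoothing the free part* of the action. The next lemma explains the name.

**Lemma 2.1.** *Suppose that $K$ is finite and $n\ge5$. Then $[f\circ c]$ admits a smooth $K$-action that is topologically conjugate to the given linear action, and that agrees with it near $\infty$.*

*Proof.* By the classification theorem of smoothing theory [KS77, Essay IV], $f$ classifies a smooth structure on $\bar U$ that is standard outside a compact set. Pull this structure back along the covering $U\to\bar U$, and extend it by the standard structure to $S^n$. The result is a $K$-invariant smooth structure on $S^n$. The classification is natural for local homeomorphisms, so this structure is classified by $f\circ c$. $\square$

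### 2.2. From orbit spaces to the transfer

Let $G$ be a finite group with real regular representation $\rho$. For $s\ge2$, let $E_s$ be the Stiefel manifold of linear isometric embeddings $\rho\to\mathbb R^{|G|+s}$. It is a closed $(s-1)$-connected manifold with a free $G$-action, and it is an invariant submanifold of
$$\operatorname{Hom}(\rho,\mathbb R^{|G|+s})\cong\rho^{\oplus(|G|+s)}.$$
Put $B_s=E_s/G$, so that $\bigcup_sB_s=BG$. Let
$$\tau_s:\Sigma^\infty (B_s)_+\longrightarrow\Sigma^\infty(E_s)_+\longrightarrow S^0$$
be the transfer followed by the collapse map. These maps are the restrictions of the transfer $\tau:\Sigma^\infty BG_+\to S^0$.

**Lemma 2.2.** *For each $s$ there is an $m\ge|G|+s$ such that, with $V=\rho^{\oplus 2m}$, the bundle $E_s\times_GV$ over $B_s$ has a trivialization whose pullback to $E_s$ is homotopic to the product trivialization of $E_s\times V$.*

*Proof.* Choose $s'>\dim E_s$. The bundle $E_{s'}\times_G\rho$ becomes trivial on a finite cover, so its rational Pontryagin classes vanish. It therefore has finite order in $\widetilde{KO}(B_{s'})$. For a large and sufficiently divisible $m$, the bundle $E_{s'}\times_GV$ is then stably trivial, and hence trivial for reasons of rank.

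Choose a trivialization. Its pullback differs from the product trivialization by a map $E_{s'}\to GL(V)$. The inclusion $E_s\to E_{s'}$ is nullhomotopic, so this map is homotopic to a constant on $E_s$. Correct the trivialization by that constant and restrict it to $B_s$. $\square$

**Proposition 2.3.** *Let $s$ and $V$ be as in Lemma 2.2. Let $r\ge1$ and $n\ge5$, with $n>r\dim V$. Every homotopy sphere in the image of*
$$(\tau_s^{\wedge r}\wedge1)_*:\pi_n\big((B_s^r)_+\wedge\mathbf t\big)\longrightarrow\pi_n\mathbf t=\Theta_n \tag{1}$$
*admits a smooth, topologically linear action of $G^r$. The action has a fixed point with tangent representation*
$$W=V_1\oplus\dots\oplus V_r\oplus\mathbb R^{\,n-r\dim V},$$
*where $G^r$ acts on $V_i=V$ through its $i$-th factor.*

*Proof.* Write $E=E_s^r$ and $B=B_s^r$. Then $E$ is an invariant submanifold of $W$ on which $G^r$ acts freely. Let $U$ be an invariant open tubular neighbourhood of $E$ on which the action is free. Then $U^+$ is the Thom space of the normal bundle $\nu$ of $E$, and $\bar U^+$ is the Thom space of $\bar\nu=\nu/G^r$. With $\bar W=E\times_{G^r}W$, we have
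$$\bar\nu\oplus TB\cong\bar W .$$

By Atiyah duality [Ati61], the spectrum $\Sigma^\infty\bar U^+$ is dual to the Thom spectrum $B^{-\bar W}$, and $\Sigma^\infty U^+$ is dual to $\Sigma^{-n}\Sigma^\infty E_+$. The collapse $S^n\to U^+$ is dual to the map induced by $E_+\to S^0$. The projection $U^+\to\bar U^+$ is dual to the transfer of the covering $E\to B$, twisted by $-\bar W$. So $c$ is dual to
$$B^{-\bar W}\xrightarrow{\ \mathrm{tr}\ }\Sigma^{-n}\Sigma^\infty E_+\longrightarrow S^{-n}.$$

The product of the trivializations of Lemma 2.2 trivializes $\bar W$, and its pullback to $E$ is homotopic to the product trivialization. The displayed composite is therefore $\Sigma^{-n}\tau_s^{\wedge r}$. It follows that
$$c^*:[\bar U^+,TOP/O]\longrightarrow\pi_n(TOP/O)$$
is identified with (1).

Every based map from the Thom space $\bar U^+$ is homotopic to one that is constant near the basepoint. Lemma 2.1 now gives the action, and $\infty$ is a fixed point with tangent representation $W$. $\square$

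The representation $W$ is faithful, so these actions are effective.

### 2.3. Adding bp spheres

**Lemma 2.4.** *In the situation of Proposition 2.3, every bp sphere of dimension $n$ admits a smooth $G^r$-action with a fixed point whose tangent representation is $W$.*

*Proof.* If $n$ is even, the only bp sphere is $S^n$. Let $n=2q-1$. By Brieskorn [Bri66], every bp sphere of dimension $n$ is, up to orientation, the link of a singularity
$$z_0^a+z_1^b+z_2^2+\dots+z_q^2=0$$
for suitable $a$ and $b$. The group $O(q-1)$ acts on the coordinates $z_2,\dots,z_q$. Its fixed set in the link is the nonempty curve $z_2=\dots=z_q=0$. The tangent representation along this curve is $\mathbb R\oplus\mathbb R^{q-1}\oplus\mathbb R^{q-1}$.

Since $V=\rho^{\oplus2m}$ and $r\dim V\le n-1$, we can let $G^r$ act on $\mathbb R^{q-1}$ by one copy of $\rho^{\oplus m}$ for each factor, together with a trivial summand. The tangent representation of $G^r$ is then $W$. $\square$

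### 2.4. Summary of the reduction

The representation $W$ has a trivial summand, so equivariant connected sums at the fixed points can be formed with either orientation. Combining Proposition 2.3 and Lemma 2.4 gives the following.

**Corollary 2.5.** *Let $n\ge5$ and $n>r\dim V$, and suppose that $\theta$ lies in the image of (1). Then every homotopy $n$-sphere $\Sigma$ with $\varphi(\Sigma)=\pm\varphi(\theta)$ admits a smooth effective $G^r$-action.*

## 3. Periodic self-maps and the transfer

Let $DX$ be the Spanier–Whitehead dual of $X$. Put
$$R=X\wedge DX,\qquad w=v\wedge1:\Sigma^dR\to R,$$
and let $\iota:S^0\to R$ be the coevaluation map. Choose $e$ so that the cells of $R$ lie in dimensions between $-e$ and $e$. We omit suspensions from the names of maps.

### 3.1. From the stable stems to $TOP/O$

We use the following results of Sullivan; see [MM79, Chapters 4, 5 and 7].

- At the prime $2$, the space $F/TOP$ is a product of Eilenberg–MacLane spaces.
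- At an odd prime $p$, there is a splitting $(F/O)_{(p)}\simeq BSO_{(p)}\times C$, where $C$ is the cokernel-of-$J$ space. The inclusion of $C$ lifts to $(TOP/O)_{(p)}$, and it also lifts to $SF_{(p)}$.

**Proposition 3.1.** *There is an integer $j$, depending only on $X$ and $v$, with the following property. If $\alpha\in\pi_n^s$ is divisible by $v^t$, with $n\ge5$ and $t\ge2j$, then there is a map $\ell$ such that the composite*
$$\theta:\ S^n\xrightarrow{\ \iota\ }\Sigma^nR\xrightarrow{\ w^{t-2j}\ }\Sigma^{n-(t-2j)d}R\xrightarrow{\ \ell\ }\mathbf t$$
*satisfies $\varphi(\theta)=\pm\alpha$ in $\operatorname{coker}J_n$.*

*Proof.* Choose $j$ with $jd\ge4e+d+2$.

Write $\alpha=bv^ta$, and let $Da$ be the dual of $a$. Up to sign, $\alpha$ is the composite
$$S^n\xrightarrow{\ \iota\ }\Sigma^nR\xrightarrow{\ w^t\ }\Sigma^{n-td}R\xrightarrow{\ b\wedge Da\ }S^0 .$$
If $n-td<-e$, the last map is null, and we take $\ell=0$. So we may assume that $n-td\ge-e$.

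Put $k=n-(t-j)d$. Then $k\ge3e+d+2$. By the Freudenthal suspension theorem, there is a simply connected finite complex $Y$ with $\Sigma^\infty Y\simeq\Sigma^kR$, and $\iota$ and $w$ are realized by maps of spaces $S^k\to Y$ and $\Sigma^dY\to Y$. In particular,
$$z=w^{t-2j}\iota:S^n\longrightarrow\Sigma^{jd}Y$$
is a map of spaces.

The stable map $(b\wedge Da)\,w^j:\Sigma^kR\to S^0$ is adjoint to a map $Y\to Q_0S^0\simeq SF$. Let $g$ be the composite
$$g:\Sigma^{jd}Y\xrightarrow{\ w^j\ }Y\longrightarrow SF\longrightarrow F/O .$$
Then $g_*z\in\pi_n(F/O)$ is the image of $\pm\alpha$. The reduced homology of $Y$ is finite and $p$-primary, so we may localize the targets of maps from $Y$ and its suspensions at $p$.

Suppose that $p=2$. Since $jd>2e$, the map $w^j:\Sigma^{jd}Y\to Y$ is zero on reduced cohomology with any coefficients, for degree reasons. So the composite of $g$ with $F/O\to F/TOP$ is null. Hence $g$ lifts to a map $g':\Sigma^{jd}Y\to TOP/O$.

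Suppose that $p$ is odd. Let $g'$ be the composite
$$\Sigma^{jd}Y\xrightarrow{\ g\ }(F/O)_{(p)}\longrightarrow C\longrightarrow(TOP/O)_{(p)} .$$
The class $g_*z$ is torsion and $\pi_nBSO_{(p)}$ is torsion-free, so $g_*z$ lies in $\pi_nC$.

In both cases, $g'_*z$ maps to $g_*z$ in $\pi_n(F/O)$. Let $\ell$ be the map of spectra adjoint to $g'$. Then $\theta=g'_*z$ has the required invariant. $\square$

### 3.2. Factoring a self-map through the transfer

Let $T(h)=v^{-1}X$ be the mapping telescope of $v$, and let $L$ denote Bousfield localization at $T(h)$.

**Theorem 3.2** (Kuhn [Kuh04]). *Let $G$ be a finite group acting trivially on the spectrum $LS^0$. Then the norm map $(LS^0)_{hG}\to(LS^0)^{hG}$ is a $T(h)$-equivalence.*

**Proposition 3.3.** *There are integers $s$ and $N_0$ such that, for every $r\ge1$, the map $w^{N_0r}$ factors as*
$$\Sigma^{N_0rd}R\xrightarrow{\ u_r\ }(B_s^r)_+\wedge R\xrightarrow{\ \tau_s^{\wedge r}\wedge1\ }R .$$

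*Proof.* The map $\tau\wedge LS^0$ is the composite
$$(LS^0)_{hG}\longrightarrow(LS^0)^{hG}\longrightarrow LS^0$$
of the norm and the forgetful map. The forgetful map has a section, because the action is trivial. By Theorem 3.2, the map $L\tau$ has a section.

Smashing with $w^{-1}R=T(h)\wedge DX$ turns $T(h)$-equivalences into equivalences. Hence
$$\tau\wedge1:BG_+\wedge w^{-1}R\longrightarrow w^{-1}R$$
has a section, and the canonical map $R\to w^{-1}R$ lifts through it.

The spectrum $R$ is finite. So the lift factors through $(B_s)_+\wedge\Sigma^{-N_0d}R$ for some $s$ and $N_0$. After increasing $N_0$, the homotopy that exhibits it as a lift also exists at this finite stage. We obtain a map
$$u_1:\Sigma^{N_0d}R\to(B_s)_+\wedge R\qquad\text{with}\qquad(\tau_s\wedge1)\,u_1=w^{N_0}.$$

Define $u_r=(1\wedge u_{r-1})\circ u_1$ inductively. Then
$$(\tau_s^{\wedge r}\wedge1)\,u_r=\big(\tau_s\wedge w^{N_0(r-1)}\big)\,u_1=w^{N_0(r-1)}(\tau_s\wedge1)\,u_1=w^{N_0r}.\qquad\square$$

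Two features of this proposition are essential. The manifold $B_s$ does not grow as we move along a family, so a single representation $V$ serves for all of its members. In addition, each new factor of $G$ costs only a fixed power of $v$.

## 4. Geometric consequences

*Proof of Theorem A.* Take $j$ from Proposition 3.1, take $s$ and $N_0$ from Proposition 3.3, and take $V$ from Lemma 2.2. Choose
$$N\ge\max\{\,N_0+2j,\ \dim V+1,\ 5\,\}.$$

Let $n\ge Nr$, and let $\alpha\in\pi_n^s$ be divisible by $v^{Nr}$. By Proposition 3.1, there is a class
$$\theta=\ell\circ w^{Nr-2j}\circ\iota\in\Theta_n$$
with $\varphi(\theta)=\pm\alpha$.

Since $Nr-2j\ge N_0r$, Proposition 3.3 gives a class $y\in\pi_n\big((B_s^r)_+\wedge\Sigma^{n-(Nr-2j)d}R\big)$ with
$$(\tau_s^{\wedge r}\wedge1)_*y=w^{Nr-2j}\iota .$$
The map (1) then sends $(1\wedge\ell)_*y$ to $\theta$.

We have $n>r\dim V$. So Proposition 2.3 gives a topologically linear smooth effective action on $\theta$. By Corollary 2.5, every homotopy sphere whose invariant is represented by $\alpha$ has a smooth effective action. Such a sphere differs from $\pm\theta$ by a bp sphere. $\square$

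*Proof of Corollary B.* The class $\alpha_t$ is divisible by $v^t$ and lies in dimension $n=n_0+td$, for a constant $n_0$. Choose $0<\delta<1/(Nd)$ and put $r=\lfloor\delta n\rfloor$. For large $t$ we have $r\ge1$, $t\ge Nr$ and $n\ge Nr$, so Theorem A applies. Only finitely many spheres are left out, because each $\Theta_n$ is finite. $\square$

**Remark 4.1.** The image of (1) is a subgroup of $\Theta_n$, and it grows with $s$. It contains $|G|^r\Theta_n$, because $\tau_s$ has degree $|G|$ on a point of $B_s$.

So Theorem A extends to any finite list of self-maps $v$, at various primes and heights. The invariant may then be a sum of classes, each divisible by the $Nr$-th power of one of these maps, together with an arbitrary class of order prime to $|G|$.

**Remark 4.2.** Let $G=\mathbb Z/p$ and fix $i>0$. By the Kahn–Priddy theorem [KP72], all of $\pi_i^s$ lies in the image of $\tau_s$ for some $s$. The map (1) is $\pi_*^s$-linear, so its image for $r=1$ contains $\pi_i^s\cdot\pi_{n-i}\mathbf t$. Hence, for large $n$, Question 1.2 also has a positive answer for these products.

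## 5. Analysis for the circle

Theorem 3.2 has no counterpart for $S^1$. We now show that its geometric consequence fails as well.

*Proof of Theorem C.* Write the linear action as $S^n=V\cup\{\infty\}$, where $V$ is a faithful representation of $S^1$ of dimension $n$. Let $V_0$ be the subspace fixed by $\mathbb Z/p\subset S^1$, and let $V_0^\perp$ be its orthogonal complement. Then $V_0^\perp$ is nonzero, of some dimension $2k$, and $\dim V_0$ is even.

The free part of $V$ is an open subset of $V\setminus V_0$. So the class of $\Sigma$ factors as
$$S^n\xrightarrow{\ c\ }Q\xrightarrow{\ f\ }TOP/O,\qquad Q=\big((V\setminus V_0)/S^1\big)^+ .$$

We first compute the $p$-local homology of $Q$. All isotropy groups on $V\setminus V_0$ are finite of order prime to $p$. Hence $Q$ has the $p$-local homology of the based homotopy orbit space of
$$(V\setminus V_0)^+=S^{V_0\oplus\mathbb R}\wedge S(V_0^\perp)_+ .$$
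The weights of $V_0^\perp$ are prime to $p$. By the Gysin sequence, $S(V_0^\perp)_{hS^1}$ has the $p$-local homology of $\mathbb CP^{k-1}$. By the Thom isomorphism, $\widetilde H_*(Q;\mathbb Z_{(p)})$ is free and concentrated in odd degrees.

Now localize at $p$ and form the composite
$$Q\xrightarrow{\ f\ }TOP/O\longrightarrow F/O\longrightarrow C\longrightarrow SF\simeq Q_0S^0 .$$
Let $f':\Sigma^\infty Q\to S^0$ be its adjoint. As in Section 3.1, the class $f'\circ c$ represents the $p$-component of $\pm\varphi(\Sigma)$.

Regard $f'$ as an element of $\pi_0DQ$. The module $BP_*DQ$ is free and concentrated in odd degrees. So the Adams–Novikov spectral sequence of $DQ$ vanishes in stem $0$ in filtrations $0$ and $2$.

It remains to exclude filtration $1$. The space $C$ is acyclic for $p$-local $K$-theory [HoS78]. Since $f'$ factors through $\Sigma^\infty C$, it becomes null after $E(1)$-localization. Its class in $\operatorname{Ext}^1_{E(1)_*E(1)}(E(1)_*,E(1)_*DQ)$ therefore vanishes. Because $BP_*DQ$ is free, the map
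$$\operatorname{Ext}^1_{BP_*BP}(BP_*,BP_*DQ)\longrightarrow\operatorname{Ext}^1_{E(1)_*E(1)}(E(1)_*,E(1)_*DQ)$$
is injective. This is a form of the Hattori–Stong theorem; see [HSt05].

So $f'$ has Adams–Novikov filtration at least $3$, and the same holds for $f'\circ c$. At an odd prime, the image of $J$ is zero in even stems, and $\beta_t$ has filtration exactly $2$ [MRW77]. This proves the last assertion. $\square$

Thus every finite cyclic group acts on almost all $\beta_t$-spheres by a re-smoothing of the free part of a linear action, but the circle never does. Any positive answer to Question 1.1 needs constructions that alter the action near its non-free orbits.
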